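\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\val}{val}
\numberwithin{equation}{section}

\begin{document}
\title{Growth and Identities of Finitely Presented Monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a form of Higman's embedding theorem which controls growth. Every recursively presented monoid, with a zero adjoined, is a local submonoid of a finitely presented monoid whose growth is larger by at most a polynomial factor, and which satisfies a non-trivial semigroup identity exactly when the original monoid does. It follows that a finitely presented monoid of polynomial growth need not satisfy any such identity. We show that this remains so when the defining relations preserve length, as they do for the plactic monoids. The embedding also works for associative algebras. It yields finitely presented algebras of finite Gelfand--Kirillov dimension whose Jacobson radical is not nil, answering a question attributed to Amitsur, and we determine exactly the fields over which these exist.
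\end{abstract}

The \textit{plactic monoid} of rank $n$, whose elements are the semistandard Young tableaux with entries at most $n$, is among the best understood infinite monoids. It has polynomial growth, it is defined by finitely many relations which preserve length, and it has a finite complete rewriting system \cite{CGM}. Kubat and Okni\'nski \cite{KO} conjectured that it satisfies a non-trivial semigroup identity. Johnson and Kambites \cite{JK} proved this by representing it faithfully by upper triangular tropical matrices, and shorter identities were later found by Aird \cite{Aird}.

Behind this line of work lies a general problem: how much of Gromov's theorem survives for semigroups? A finitely generated group of polynomial growth is virtually nilpotent \cite{Gromov}, and so satisfies a non-trivial semigroup identity \cite{Malcev}. Grigorchuk \cite{Grig88} extended this to cancellative semigroups. Shneerson \cite{Shneerson} showed that it fails for finitely generated semigroups in general, and this is part of the reason for asking about concrete examples such as plactic and tropical monoids (see \cite{CM,IM}). It is natural to suspect that finite presentability restores the implication, in which case the theorem of Johnson and Kambites would be one instance of a general principle. We know of no earlier result deciding this. We show that there is no such principle: one finitely presented monoid of polynomial growth can contain every finite semigroup (Corollary~\ref{cor_allfinite}), and identities can be absent even when the defining relations preserve length (Theorem~\ref{thm_homog}).

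The first of these examples comes from a general embedding theorem. Higman \cite{Higman} proved that every recursively presented group embeds in a finitely presented one. The analogues for semigroups and algebras are due to Murskii \cite{Murskii} and Belyaev \cite{Belyaev}, and Birget \cite{Birget} gave a version which controls the complexity of the word problem. Our main result (Theorem~\ref{thm_main}) controls the growth, to within a factor $\ell^{10}$, and also the existence of identities. In particular, a finitely generated monoid embeds in a finitely presented monoid of polynomial growth if and only if it is recursively presented and itself has polynomial growth.

A related question concerns radicals, which have been studied for the plactic algebras in \cite{CO}. Amitsur \cite{Amitsur} proved that the Jacobson radical of a finitely generated algebra over an uncountable field is nil. Beidar \cite{Beidar} showed that this fails over countable fields, and Bell \cite{Bell} gave examples of finite Gelfand--Kirillov dimension. The question of whether the radical of a \textit{finitely presented} algebra must be nil is usually attributed to Amitsur (see the survey \cite{Smok}), and to our knowledge has not been answered. Our embedding realises the given object as a corner of the new one, and so transports radicals. We deduce that the answer is negative, even in finite Gelfand--Kirillov dimension, over precisely those fields which have finite transcendence degree over their prime field (Corollary~\ref{cor_radical}).

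Several ingredients are familiar. The simulation of counter machines by semigroup relations goes back to Gurevich \cite{Gurevich} (see \cite{KS}), and Belov and Ivanov \cite{BI} used machines to build finitely presented semigroups with unusual growth. Machines which stop from every configuration were considered by Davis \cite{Davis}. Placing a countably generated algebra in a corner of a finitely generated one is the method of \cite{Beidar,Bell}. What has to be overcome here is that the auxiliary generators can be multiplied in ways which describe no meaningful computation, and such products usually force exponential growth. We confine them by means of a quiver, and use a clock to make every configuration, meaningful or not, equal to zero or to a short word in the original generators.

Four sections follow. Section~\ref{sec_prelim} fixes notation and gives two lemmas about monoids defined by quivers. Section~\ref{sec_machines} proves the embedding theorem for monoids. Section~\ref{sec_identities} applies it to identities and constructs the length-preserving example. Section~\ref{sec_algebras} treats algebras.

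\section{Preliminaries}\label{sec_prelim}

We write $\N$ for the non-negative integers, $X^*$ for the free monoid on $X$, and $M^0$ for the monoid $M$ with a new zero adjoined. If $e$ is an idempotent of a monoid $T$ then $eTe$ is a \textit{local submonoid}, or \textit{corner}, of $T$. Embeddings are not required to preserve the identity element. For a monoid $T$ with a given finite generating set, the \textit{growth function} $\gamma_T(\ell)$ counts the elements represented by words of length at most $\ell$.

We allow countably many generators in a recursive presentation. Thus a monoid $M$ is \textit{recursively presented} if it is given by generators $g_0,g_1,\dots$ and a recursively enumerable set of relations. Give $g_i$ the \textit{weight} $i+1$, and let $\beta_M(\ell)$ be the number of elements represented by words of total weight at most $\ell$. If $M$ is finitely generated then we set all the remaining generators equal to $1$, so that $\beta_M(\ell) \leq \gamma_M(\ell) \leq \beta_M(C\ell)$ for some constant $C$.

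An \textit{identity} will always mean a semigroup identity. A semigroup which satisfies a non-trivial identity satisfies one in two letters $a,b$ in which each letter occurs equally often on the two sides. Indeed, we may first substitute distinct words $a^ib$ for the variables, and then replace $u=v$ by $ucv=vcu$, choosing $c \in \{a,b\}$ so that the sides differ. An identity of this form passes from $M$ to $M^0$.

Let $Q$ be a finite quiver. Its \textit{path monoid} $\Pi(Q)$ consists of all paths, including a trivial path at each vertex, together with an identity element $1$ and a zero $0$. Paths are concatenated from left to right, and the product is $0$ when they cannot be concatenated. A \textit{relation} is an equation $r=r'$, where $r$ is a path and $r'$ is either $0$ or a path with the same endpoints. The quotient of $\Pi(Q)$ by a set $R$ of relations is denoted by $T(Q,R)$. We take the arrows, the trivial paths and $0$ as its generators. It is finitely presented if $R$ is finite.

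Each of our quivers has a \textit{base vertex} $o$, and we write $e$ for the trivial path at $o$. A \textit{return} is a non-trivial path from $o$ to $o$ which does not visit $o$ in between. So $e\Pi(Q)e$ is the free monoid on the returns, with a zero adjoined. An \textit{instance} of the relation $r=r'$ is an equation $prp'=pr'p'$ in which $prp'$ is a path from $o$ to $o$.

\begin{lemma}\label{lemma_corner}
The corner $eT(Q,R)e$ is the quotient of $e\Pi(Q)e$ by the congruence generated by the instances of the relations in $R$.
\end{lemma}
\begin{proof}
The natural map from $e\Pi(Q)e$ is onto, and the instances hold in its image. If two elements have the same image then they are joined by a chain of applications of relations in $\Pi(Q)$. Multiplying the whole chain by $e$ on both sides turns each step into an instance or into the equation $0=0$.
\end{proof}

Call $Q$ \textit{thin} if, once $o$ is deleted, every closed path is a power of a loop and each vertex has at most one loop.

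\begin{lemma}\label{lemma_identity}
If $Q$ is thin then $T=T(Q,R)$ satisfies a non-trivial identity if and only if $eTe$ does.
\end{lemma}
\begin{proof}
One direction is clear. Suppose that $eTe$ satisfies $u(a,b)=v(a,b)$, where $u$ and $v$ are distinct words of equal length. For $x,y \in T$ put $s=xy$ and $t=yx$. We claim that
\[ u(s^2,st)\,s \ = \ v(s^2,st)\,s. \]
This identity is non-trivial, since $xyxy$ and $xyyx$ are distinct words of equal length.

The claim is obvious if $s=t$ or $s=0$. Otherwise $x$ and $y$ are represented by paths which can be concatenated. Suppose that their concatenation avoids $o$. It is not closed, or else thinness would give $s=t$. Hence $s^2=0$ and $t=0$, and both sides are $0$. In the remaining case $s=pp'$, where $p$ ends at $o$ and $p'$ starts there. For any word $w$ we then have
\[ w(s^2,st)\,s \ = \ p \; w(p'sp,\,p'tp) \; p', \]
and the claim follows because $p'sp$ and $p'tp$ lie in $eTe$.
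\end{proof}

\section{Finite Presentations from Counter Machines}\label{sec_machines}

In this section we attach to a counter machine a finitely presented monoid in which each configuration is equal to the word which it will go on to print. One further relation will then impose a whole recursively enumerable set of relations on the printed words.

A \textit{machine} with $k$ counters and finite output alphabet $X$ has finitely many states. Each state $q$ carries one instruction, of one of the following kinds.
\begin{itemize}
\item[(A)] Add $1$ to counter $i$ and pass to state $q'$.
\item[(T)] If counter $i$ is positive, subtract $1$ from it and pass to $q'$; otherwise pass to $q''$.
\item[(P)] Print the word $u \in X^*$ and pass to $q'$.
\item[(H)] Print the word $u \in X^*$ and halt.
\item[(F)] Fail.
\end{itemize}
A \textit{configuration} is a pair $(q,x)$, where $q$ is a state and $x \in \N^k$. The machine is \textit{total} if the run from every configuration halts or fails. In that case $\val(q,x) \in (X^*)^0$ denotes the word printed if the run halts, and $0$ if it fails.

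\begin{lemma}\label{lemma_clock}
Let $U \subseteq (X^*)^m$ be recursively enumerable. There is a total machine with four counters, and with distinguished states $q^1,\dots,q^m$, such that
\begin{itemize}
\item[(i)] the tuples $(\val(q^1,x),\dots,\val(q^m,x))$ for $x \in \N^4$ are exactly the elements of $U$ and the tuple $(0,\dots,0)$; and
\item[(ii)] for every configuration $(q,x)$, the value $\val(q,x)$ is $0$ or a word of length at most $x_4+1$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $U$ as the image of a partial recursive function $f$ on $\N$. There is a machine without failure instructions, printing one letter of $X \times \{1,\dots,m\}$ at a time, which on input $y$ halts exactly when $f(y)$ is defined, and for which the letters printed with tag $j$ then spell the $j$th component of $f(y)$. Three counters suffice. Indeed, by Minsky's theorem \cite[Chapter 14]{Minsky} two counters can simulate any number, with contents coded as products of prime powers, and the third lets us convert the input $y$ to $2^y$. Let the input be in counter $1$, and let the machine begin by emptying counters $2$ and $3$.

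Make $m$ copies of this machine. In copy $j$, print the letters with tag $j$ without their tag, and print the empty word in place of the others. Before every instruction insert a test which subtracts $1$ from counter $4$, and leads to failure if that counter is empty. Let $q^j$ be the first state of copy $j$.

A run from any configuration $(q,x)$ now executes at most $x_4+1$ of the original instructions, which gives totality and (ii). The runs from $(q^1,x),\dots,(q^m,x)$ act identically on the counters. So they all fail, or else they all halt and print the components of $f(x_1)$. The first happens when $x_4=0$, and the second when $f(x_1)$ is defined and $x_4$ is large.
\end{proof}

Now fix a total machine with $k$ counters. Its quiver $Q$ has a base vertex $o$, further vertices $l_i$ and $r_i$ for $1 \leq i \leq k$, and the following arrows:
\begin{itemize}
\item a loop at $o$ for each letter of $X$;
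\item a loop $c_i$ at $l_i$, and a loop $\bar c_i$ at $r_i$;
\item arrows $s_i : l_i \to l_{i+1}$ and $\bar s_i : r_i \to r_{i+1}$ for $1 \leq i<k$, together with $s_0 : o \to l_1$ and $\bar s_k : r_k \to o$;
\item an arrow $q_i : l_i \to r_i$ for each state $q$ and each $i$.
\end{itemize}
This quiver is thin. Apart from the letters of $X$, its returns are the paths
\[ s_0 \, c_1^{x_1} s_1 \cdots s_{i-1} \, c_i^{y} \, q_i \, \bar c_i^{\,y'} \, \bar s_i \cdots \bar c_k^{\,x_k} \, \bar s_k . \]
We say that such a return has \textit{type} $(q,x)$, where $x_i=y+y'$. Its length is $x_1+\dots+x_k+k+2$.

Let $R$ consist of the \textit{sliding relations}
\[ c_i q_i = q_i \bar c_i \quad (1 \leq i \leq k), \qquad s_i q_{i+1} = q_i \bar s_i \quad (1 \leq i < k) \]
for all states $q$, together with the following relations for each state $q$, according to its instruction:
\begin{itemize}
\item[(A)] $q_i = c_i q'_i$;
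\item[(T)] $c_i q_i = q'_i$ and $s_{i-1} q_i \bar s_i = s_{i-1} q''_i \bar s_i$;
\item[(P)] $s_0 q_1 = u \, s_0 q'_1$;
\item[(H)] $c_i q_i = q_i$ for all $i$, and $s_0 s_1 \cdots s_{k-1} q_k \bar s_k = u$;
\item[(F)] $q_1=0$.
\end{itemize}
Here the empty word is read as the trivial path $e$. The sliding relations move the state arrow freely along a path. In particular they identify any two returns of the same type.

Let $\Phi : e\Pi(Q)e \to (X^*)^0$ be the morphism which fixes $0$ and the letters of $X$, and sends each return of type $(q,x)$ to $\val(q,x)$.

\begin{lemma}\label{lemma_machine}
Every path $w$ from $o$ to $o$ can be turned into $\Phi(w)$ by sliding and by applying the relations \textup{(A)}--\textup{(F)} from left to right. The map $\Phi$ induces an isomorphism $eT(Q,R)e \cong (X^*)^0$. If further relations are imposed, then the corner becomes the quotient of $(X^*)^0$ by the images under $\Phi$ of their instances.
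\end{lemma}
\begin{proof}
Consider a return of type $(q,x)$. We can slide the state arrow to a place where a relation for its instruction applies. For a test of counter $i$, the first relation is available when $x_i>0$ and the second when $x_i=0$. Applying the relation gives a return whose type is the next configuration, preceded by any word printed. For a halting state the relations empty the counters and then leave $u$, and for a failing state they give $0$. Since the machine is total, induction on the length of the run proves the first statement.

Conversely, the left-hand side of each relation in $R$ lies within a single return in any instance. So an instance either changes a return without changing its type, or carries out one step of the machine, or lowers a counter in a halting state. Here we use the fact that a return containing $c_iq_i$ has $x_i>0$, while one containing $s_{i-1}q_i\bar s_i$ has $x_i=0$. None of these operations changes the value of $\Phi$. Hence the instances generate exactly the kernel of $\Phi$, and the remaining statements follow from Lemma~\ref{lemma_corner}.
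\end{proof}

We call a path \textit{open} if it avoids $o$, or if it visits $o$ exactly once and does so at one of its ends. The trivial path $e$ is open. Every path is open or has the form $pwp'$, where $p$ and $p'$ are open and $w$ is a path from $o$ to $o$.

\begin{lemma}\label{lemma_count}
Modulo sliding there are $O(\ell^k)$ open paths of length at most $\ell$. If the machine has four counters and satisfies condition \textup{(ii)} of Lemma~\ref{lemma_clock}, then in $T(Q,R)$ every path of length at most $\ell$ is equal to $0$, to an open path of length at most $\ell$, or to a product $pwp'$, where $p$ and $p'$ are open, $w \in X^*$, and all three have length at most $\ell$.
\end{lemma}
\begin{proof}
An open path contains at most one state arrow. Modulo sliding it is determined by its endpoints, its state if it has one, and the number of loops it uses for each of the $k$ counters. For the second statement, condition (ii) shows that the value of a return is $0$ or is no longer than the return itself. Now apply Lemma~\ref{lemma_machine}.
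\end{proof}

\begin{theorem}\label{thm_main}
Let $M$ be a recursively presented monoid. There is a finitely presented monoid $T$ such that
\begin{itemize}
\item[(i)] $M^0$ is isomorphic to a corner of $T$;
\item[(ii)] $\beta_M(\ell) \leq \gamma_T(2\ell)$ and $\gamma_T(\ell) \leq C \ell^{10} \beta_M(\ell)$ for some constant $C$ and all $\ell \geq 1$; and
\item[(iii)] $T$ satisfies a non-trivial identity if and only if $M$ does.
\end{itemize}
A presentation of $T$ can be computed from a program enumerating the relations of $M$.
\end{theorem}
\begin{proof}
We first pass to a finitely generated monoid. Let $Q'$ have a base vertex $o'$ and one other vertex, with an arrow $\lambda$ from $o'$ to that vertex, a loop $b$ there, and an arrow $\rho$ back. Its returns are the paths $\lambda b^i \rho$ for $i \in \N$. Let $R'$ be obtained from the relations of $M$ by writing $\lambda b^i\rho$ for $g_i$, and put $M'=T(Q',R')$. By Lemma~\ref{lemma_corner} the corner of $M'$ at $o'$ is $M^0$.

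The length of $\lambda b^i\rho$ lies between the weight of $g_i$ and twice that weight, and $Q'$ has $O(\ell)$ open paths of length at most $\ell$. Hence
\begin{equation}\label{eq_step1}
\beta_M(\ell) \leq \gamma_{M'}(2\ell) \qquad \text{and} \qquad \gamma_{M'}(\ell) = O(\ell^2 \beta_M(\ell)).
\end{equation}

The monoid $M'$ has a presentation $\langle X \mid U \rangle$, where $X$ is its finite generating set and $U \subseteq (X^*)^2$ is recursively enumerable. Let $z \in X$ be the letter representing the zero of $M'$. Apply Lemma~\ref{lemma_clock} to $U$, form $Q$ and $R$ for the resulting machine, and put
\[ T \ = \ T\big(Q, \ R \cup \{ q^1_1=q^2_1, \ z=0 \}\big). \]
This monoid is finitely presented. The images under $\Phi$ of the instances of $q^1_1=q^2_1$ are the equations
\[ w \val(q^1,x) w' = w \val(q^2,x) w' \qquad (w,w' \in (X^*)^0, \ x \in \N^4). \]
By Lemma~\ref{lemma_clock}(i) these generate the same congruence on $(X^*)^0$ as $U$ does. The relation $z=0$ then identifies the two zeros. So $eTe \cong M'$ by Lemma~\ref{lemma_machine}. A corner of a corner is a corner, which proves (i).

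Lemma~\ref{lemma_count} gives $\gamma_{M'}(\ell) \leq \gamma_T(\ell) = O(\ell^8\gamma_{M'}(\ell))$, and together with \eqref{eq_step1} this proves (ii). Both quivers are thin, so two applications of Lemma~\ref{lemma_identity} prove (iii). Every step of the construction is effective.
\end{proof}

A finitely generated subsemigroup of a finitely presented monoid is recursively presented, and it grows no faster than that monoid, up to a linear change of variable. So we obtain an exact criterion.

\begin{corollary}\label{cor_criterion}
A finitely generated monoid embeds in a finitely presented monoid of polynomial growth if and only if it is recursively presented and has polynomial growth. The same holds with ``subexponential'' in place of ``polynomial''.
\end{corollary}

\begin{remark}
Up to polynomial factors and linear changes of variable, Theorem~\ref{thm_main} shows that finitely presented monoids have exactly the same growth functions as finitely generated, recursively presented ones. For example, Grigorchuk's group \cite{Grig84} has intermediate growth and decidable word problem. It is therefore a maximal subgroup of a finitely presented monoid of intermediate growth. We have made no effort to reduce the exponent $10$.
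\end{remark}

\section{From Embeddings to Identities}\label{sec_identities}

We can now settle the question raised in the introduction.

\begin{corollary}\label{cor_allfinite}
There is a finitely presented monoid of growth $O(\ell^{12})$ which contains every finite semigroup, and hence satisfies no non-trivial identity.
\end{corollary}
\begin{proof}
Let $M$ be the disjoint union of $\{0,1\}$ and the full transformation monoids $\mathcal{T}_n$ for $n \geq 1$, with the product of elements of different $\mathcal{T}_n$ defined to be $0$. As generators take $0$ followed by the elements of $\mathcal{T}_1,\mathcal{T}_2,\dots$ in order. The multiplication table is a recursive presentation. If a generator in $\mathcal{T}_n$, with $n \geq 2$, has weight at most $\ell$, then $(n-1)^{n-1} \leq \ell$, and so $n^n \leq 3n\ell = O(\ell^2)$. Thus $\beta_M(\ell)=O(\ell^2)$, and Theorem~\ref{thm_main} applies. Every finite semigroup embeds in some $\mathcal{T}_n$, and every non-trivial identity fails in some finite semigroup.
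\end{proof}

\begin{corollary}
No algorithm decides, given a finite presentation of a monoid of growth $O(\ell^{12})$, whether that monoid satisfies a non-trivial identity.
\end{corollary}
\begin{proof}
Given a program, modify the monoid $M$ above by setting the elements of $\mathcal{T}_n$ equal to $0$ whenever the program halts within $n$ steps. If the program halts then $M$ is finite, and so satisfies a non-trivial identity. Otherwise $M$ is unchanged. Now use part (iii) of Theorem~\ref{thm_main} and the effectiveness of the construction.
\end{proof}

Call a monoid \textit{homogeneous} if it has a finite presentation in which the two sides of each relation have equal length. Such a monoid is residually finite and has decidable word problem. The plactic monoids are homogeneous, and one might hope that this stronger hypothesis is enough to produce identities. The proof of Theorem~\ref{thm_main} says nothing about this, because applying one relation of $M$ requires a detour through much longer words. To avoid such detours we replace the clock by a bound on space.

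\begin{lemma}\label{lemma_homog}
Let $T$ be given by a finite presentation on generators $Y$, each having a positive integer weight. Let $W \subseteq Y^*$ contain $O(\ell^d)$ words of weight at most $\ell$. Suppose that every word $w$ can be turned into an element of $W$ by applications of the relations, without passing through any word heavier than $w$. Then $T$ is a quotient of a submonoid of a homogeneous monoid of polynomial growth.
\end{lemma}
\begin{proof}
For each $y \in Y$ take as many new letters as the weight of $y$, and let $\hat y$ be their product. Extend $y \mapsto \hat y$ to words. Take two more letters $z$ and $\omega$, and call a word \textit{good} if it is a product of words $\hat y$ and letters $z$. Define $H$ by the following relations:
\begin{itemize}
\item $\hat u = \hat v$ for each relation $u=v$ of $T$, with the shorter side padded by a power of $z$;
\item $z \hat y = \hat y z$ for each $y \in Y$;
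\item $ab=\omega\omega$ for each two-letter word $ab$ which is not a factor of a good word.
\end{itemize}
Then $H$ is homogeneous. Applying a relation to a good word gives a good word, and preserves its image in $T$ under $\hat y \mapsto y$, $z \mapsto 1$. So the good words form a submonoid of $H$ which maps onto $T$.

Suppose that $w$ is turned into $w' \in W$ as in the hypothesis. Then $\hat w = \hat w' z^j$ in $H$ for some $j$, because at each step enough letters $z$ are present to apply the padded relation. Any word which is not a factor of a good word equals a power of $\omega$. Every other word is a factor of some $\hat y$, or consists of a good word with a bounded number of letters at each end. It follows that $\gamma_H(\ell)=O(\ell^{d+1})$.
\end{proof}

\begin{theorem}\label{thm_homog}
There is a homogeneous monoid of polynomial growth which satisfies no non-trivial identity.
\end{theorem}
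\begin{proof}
Let $S=\N^3$ with the product
\[ (N,m,t)(N',m',t') = \big(N'', \ \min(mm',N''), \ \min(mt'+t,N'')\big), \qquad N''=\min(N,N'). \]
This is composition of affine maps, followed by truncation. It is associative, because agreement after truncation at $N$ is a congruence on the semiring $\N$, which becomes coarser as $N$ decreases. The affine maps $x \mapsto 2x$ and $x \mapsto 2x+1$ generate a free semigroup. So any given non-trivial identity in two letters fails for $(N,2,0)$ and $(N,2,1)$ when $N$ is large, and $S$ satisfies no non-trivial identity. It suffices to find a monoid $T$, satisfying the hypotheses of Lemma~\ref{lemma_homog}, of which $S$ is a quotient of a subsemigroup.

\textbf{Step 1: two programs.} Let $X=\{\lambda_1,\lambda_2,\lambda_3,b_1,b_2,b_3,\rho\}$. For $x=(N,m,t) \in S$ define the \textit{block}
\[ B(x) = \lambda_1 b_1^{N} \lambda_2 b_2^{m} \lambda_3 b_3^{t} \rho. \]
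We describe two programs. Each expects $x=(N,m,t)$ and $y=(N',m',t')$ in counters $1$ to $6$, and zero in the other counters. Neither adds to counters $1$ to $6$, and each prints just its final letter $\rho$ in its halting instruction.

The first program prints $B(x)B(y)$, producing each letter $b_i$ immediately after subtracting $1$ from the corresponding counter.

The second begins by emptying counter $1$. After each subtraction it tries to subtract $1$ from counter $4$, and adds $1$ to counter $7$ if it succeeds. Counter $7$ then holds $N''$. Next the program computes the other two coordinates of $xy$ by copying and repeated addition, in further counters none of which ever exceeds $N''$. (To truncate, keep in a companion counter the amount by which a counter falls short of $N''$, and skip an addition when the companion is empty.) Finally it prints $B(xy)$.

The only loops needed have the form ``while counter $i$ is positive, subtract $1$ from it and run a subroutine which does not add to counter $i$''. By induction on the nesting of loops, both programs halt from every configuration. Suppose that they use counters $1$ to $k-1$. We add a $k$th counter, called the \textit{reservoir}.

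\textbf{Step 2: weights.} Give weight $k+2$ to $b_1$ and $\rho$, and to the loops $c_i$ and $\bar c_i$ for $i=1$ and $i=4$. Give weight $1$ to the other letters of $X$, the other loops, the arrows $s_i$ and $\bar s_i$, and $0$. The arrows $q_i$ have the weight of the state $q$, and the states introduced so far have weight $1$.

Now modify the programs so that they pay their way. Before each instruction (A) or (P), withdraw from the reservoir, one unit at a time, the weight of the loop to be added or of the word to be printed. If the reservoir is empty too soon, pass to a failing state of weight $1$. After each subtraction, deposit in the reservoir the weight of the loop removed. Each intermediate state has weight $1$ plus the amount in hand. Lastly, give each program a preamble which empties counters $7$ to $k$, using states of weight $k+9$, and then deposits the $k+8$ units which it has in hand. Let $q^1$ and $q^2$ be the first states of the two preambles.

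The resulting machine is total. The sliding relations preserve weight, and none of the relations (A)--(F) increases weight when read from left to right. In particular, both sides of the last relation in (H) have weight $k+2$.

Neither program fails when started in its preamble. In the first, the initial $k+8$ units pay for six letters $\lambda_i$ and one $\rho$, and each $b_i$ is paid for by the preceding subtraction. In the second, the opening loop pays as it goes and deposits at least $2(k+2)N''$ units in all. At any later time the working counters account for at most $kN''$ units, and the output before the final $\rho$ for at most $(k+4)N''+3$. Hence, whatever counters $7$ to $k$ contain, the values from $q^1$ and $q^2$ are $B(x)B(y)$ and $B(xy)$ respectively.

\textbf{Step 3: the monoid.} Form $Q$ and $R$ for this machine. Enlarge $R$ to $R^+$ by adding $q^1_1=q^2_1$, and the relation $aa'=0$ for every two-letter word $aa'$ over $X$ which is not a factor of a product of blocks. By Lemma~\ref{lemma_machine}, the corner of $T(Q,R^+)$ is $(X^*)^0$ modulo these zero relations and the relations $B(x)B(y)=B(xy)$. Applied to a product of blocks, any of these relations gives a product of blocks with the same value in $S$. So the blocks form a copy of $S$.

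No relation in $R^+$ has a trivial path as a side. We may therefore define $T$ by taking as generators the arrows of $Q$ and $0$, and as relations $R^+$, the relations making $0$ a zero, and $aa'=0$ for arrows which cannot be concatenated. There is a morphism $T \to T(Q,R^+)$ whose image contains the copy of $S$.

It remains to check the hypothesis of Lemma~\ref{lemma_homog}. A return of type $(q^1,(x,y,0,\dots,0))$ has weight
\[ (k+1)+(k+9)+(k+2)(N+N')+m+t+m'+t', \]
which is exactly the weight of $B(x)B(y)$. By Lemma~\ref{lemma_machine} it can be turned into $B(x)B(y)$ without any increase in weight, so the weight is constant throughout. We may thus start from $B(x)B(y)$, run this derivation backwards, exchange $q^1_1$ for $q^2_1$, and run forwards to $B(xy)$, without ever exceeding the original weight.

Now take any word in the generators of $T$. Without increasing its weight we can turn it into $0$, an open path, or a product $pwp'$ with $p$ and $p'$ open and $w \in X^*$. If $w$ is not a factor of a product of blocks then it contains a forbidden two-letter word, and we obtain $0$. Otherwise we merge adjacent blocks until at most one complete block remains, with a partial block on each side. Finally we slide the open paths into a standard form. By the first part of Lemma~\ref{lemma_count}, only polynomially many words of weight at most $\ell$ can result.
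\end{proof}

\begin{remark}
Izhakian and Merlet \cite{IMerlet} showed that the full tropical matrix monoid of each dimension satisfies a non-trivial identity. So the monoid in Theorem~\ref{thm_homog} has no faithful tropical representation, although it shares with the plactic monoids both polynomial growth and a finite length-preserving presentation.
\end{remark}

There is one property of the plactic monoids mentioned in the introduction which our examples are not designed to have, and we do not know whether it is enough.

\begin{question}
Does every monoid of polynomial growth with a finite complete rewriting system satisfy a non-trivial identity?
\end{question}

\section{From Monoids to Algebras}\label{sec_algebras}

In this section algebras are associative and have an identity element. For an algebra $A$ we define $\gamma_A$ and $\beta_A$ as before, taking dimensions of linear spans in place of numbers of elements. A finitely generated field is computable, so it makes sense to speak of recursively presented algebras over it.

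Lemma~\ref{lemma_corner} has an evident linear version. The corner $e(KQ)e$ of the path algebra is the free algebra on the returns. If an ideal $I$ is generated by linear combinations $r$ of paths with common endpoints, then $eIe$ is spanned by the instances $prp'$. Consequently Lemma~\ref{lemma_machine} holds for algebras, with the free algebra $K\langle X \rangle$ in place of $(X^*)^0$.

\begin{theorem}\label{thm_algebra}
Let $A$ be a recursively presented algebra over a finitely generated field $K$. Then $A$ is isomorphic to a corner of a finitely presented $K$-algebra $T$ such that $\beta_A(\ell) \leq \gamma_T(2\ell)$ and $\gamma_T(\ell)=O(\ell^{10}\beta_A(\ell))$.
\end{theorem}
\begin{proof}
We begin by bounding the number of terms in a relation. Let $\Lambda$ be a finite set which contains $-1$ and generates $K$ as a field. After clearing denominators, each relator can be written effectively as a sum of terms, each a word multiplied by a product of elements of $\Lambda$. Introduce new generators $h_j$ for the intermediate results in evaluating these expressions. Every relator then has one of the forms
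\begin{equation}\label{eq_shapes}
u+v-w, \qquad \alpha u - v \ \ (\alpha \in \Lambda), \qquad u,
\end{equation}
where $u$, $v$ and $w$ are words.

We number the new generators as follows. Enumerate the relators in an infinite list, inserting $g_0-g_0$ infinitely often. Give each new generator a number exceeding both the numbers already used and the weights of all the words in its relator. Set $h_j=0$ for each number $j$ which is skipped. Then every $h_j$ is equal in $A$ to a linear combination of words in the $g_i$ of weight at most $j$.

Let $Q'$ be the quiver from the proof of Theorem~\ref{thm_main}, with a second copy $\lambda',b',\rho'$ of its arrows attached at the base vertex. Write $\lambda b^i\rho$ for $g_i$ and $\lambda' (b')^j \rho'$ for $h_j$, and let $A'$ be the quotient of $KQ'$ by the resulting relators. Its corner at the base vertex is $A$. Our numbering ensures that closed paths of length at most $\ell$ at that vertex span a space of dimension at most $\beta_A(\ell)$. So the estimates \eqref{eq_step1} hold for $A$ and $A'$.

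Let $X$ consist of the arrows and trivial paths of $Q'$. As a quotient of $K\langle X \rangle$, the algebra $A'$ is defined by the finitely many relations of $KQ'$ and by finitely many families, one for each form in \eqref{eq_shapes}. Each family is the set of relators $\sum_{j=1}^m \alpha_j u_j$, where the coefficients $\alpha_j$ are fixed and $(u_1,\dots,u_m)$ ranges over a recursively enumerable set.

Apply Lemma~\ref{lemma_clock} to each family, and take the disjoint union of the sets of states, to obtain one total machine with four counters. Form its quiver $Q$ and relations $R$. Let $T$ be the quotient of $KQ$ by $R$, by the defining relations of $KQ'$ written in the loops $X$ at $o$, and by one relation
\[ \alpha_1 q^1_1 + \dots + \alpha_m q^m_1 = 0 \]
for each family. Then $T$ is finitely presented. By Lemma~\ref{lemma_clock}(i), the images of the instances of this last relation generate the same ideal of $K\langle X\rangle$ as the family does. So $eTe \cong A'$ by the linear version of Lemma~\ref{lemma_machine}. Finally, Lemma~\ref{lemma_count} gives $\gamma_{A'}(\ell) \leq \gamma_T(\ell) = O(\ell^8\gamma_{A'}(\ell))$.
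\end{proof}

As in Corollary~\ref{cor_criterion}, it follows that a finitely generated algebra over such a field embeds in a finitely presented algebra of finite Gelfand--Kirillov dimension if and only if it is recursively presented and has finite Gelfand--Kirillov dimension. Our last result uses the fact that the embedding is onto a corner. Write $J$ for the Jacobson radical, and recall that $J(eTe)=eJ(T)e$ for any idempotent $e$ \cite[Theorem 21.10]{Lam}.

\begin{corollary}\label{cor_radical}
For a field $K$ the following are equivalent:
\begin{itemize}
\item[(i)] $K$ has finite transcendence degree over its prime field;
\item[(ii)] some finitely presented $K$-algebra of Gelfand--Kirillov dimension at most $11$ has a Jacobson radical which is not nil;
\item[(iii)] some finitely presented $K$-algebra has a Jacobson radical which is not nil.
\end{itemize}
\end{corollary}
\begin{proof}
Suppose that (i) holds, so that $K$ is algebraic over a finitely generated subfield $K_0$. Let $A$ be the localisation of $K_0[s]$ at the ideal $(s)$. List effectively the polynomials $f_1,f_2,\dots$ with constant term $1$, and choose a computable sequence $1<n_1<n_2<\cdots$ with $n_j \geq 2^j \deg f_j$. Present $A$ by letting the generator of weight $1$ be $s$, the generator of weight $n_j$ be $f_j^{-1}$, and all other generators be $1$. This is a recursive presentation.

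The polynomial $D=\prod_j f_j^{\lfloor \ell/n_j \rfloor}$ has degree at most $\ell$. Multiplying any word of weight at most $\ell$ by $D$ gives a polynomial of degree at most $2\ell$. Hence $\beta_A(\ell) \leq 2\ell+1$. By Theorem~\ref{thm_algebra}, $A$ is a corner of a finitely presented $K_0$-algebra $T$ of growth $O(\ell^{11})$.

The $K$-algebra $T \otimes_{K_0} K$ is finitely presented, has the same growth, and has $A \otimes_{K_0} K$ as a corner. This corner is commutative and integral over $A$, so each of its maximal ideals contains $s$. Thus $s$ lies in the radical of the corner, and therefore in $J(T \otimes_{K_0} K)$. Since $s$ is not nilpotent, (ii) holds. Clearly (ii) implies (iii).

For the remaining implication we adapt the argument of Amitsur \cite{Amitsur}. Suppose that (i) fails. Let $T$ be a finitely presented $K$-algebra, and let $x \in J(T)$. There is a finitely generated subfield $K_1$ and a $K_1$-algebra $T_1$ with $T=T_1 \otimes_{K_1} K$ and $x \in T_1$. Choose $t \in K$ transcendental over $K_1$.

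The element $1-tx$ is invertible in $T$. Applying a $K_1(t)$-linear projection of $K$ onto $K_1(t)$ to its inverse gives a right inverse in $T_1 \otimes_{K_1} K_1(t)$. So $(1-tx)p=d$ for some $p \in T_1[t]$ and some non-zero $d \in K_1[t]$. In $T_1[[t]]$ we then have $p=d\sum_{i \geq 0} x^it^i$. Comparing the coefficients of a high power of $t$ shows that $x$ is algebraic over $K_1$. An algebraic element of the Jacobson radical is nilpotent, so (iii) fails.
\end{proof}

\begin{remark}
In particular Amitsur's question has a negative answer over $\mathbb{Q}$, over every finite field, and over their algebraic closures. The algebras constructed here are not semigroup algebras, since some of their defining relations have more than two terms, and we do not know whether the algebra of a finitely presented monoid can have a Jacobson radical which is not nil.
\end{remark}

\begin{thebibliography}{99}

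\bibitem{Aird} T.~Aird, \textit{Semigroup identities and varieties of plactic monoids}, arXiv:2304.12131.

\bibitem{Amitsur} S.~A.~Amitsur, \textit{Algebras over infinite fields}, Proc. Amer. Math. Soc. 7 (1956), 35--48.

\bibitem{Beidar} K.~I.~Beidar, \textit{Radicals of finitely generated algebras}, Uspekhi Mat. Nauk 36 (1981), 203--204.

\bibitem{Bell} J.~P.~Bell, \textit{Examples in finite Gelfand--Kirillov dimension}, J. Algebra 263 (2003), 159--175.

\bibitem{BI} A.~Ya.~Belov and I.~A.~Ivanov, \textit{Construction of semigroups with some exotic properties}, Comm. Algebra 31 (2003), 673--696.

\bibitem{Belyaev} V.~Ya.~Belyaev, \textit{Subrings of finitely presented associative rings}, Algebra i Logika 17 (1978), 627--638.

\bibitem{Birget} J.-C.~Birget, \textit{Time-complexity of the word problem for semigroups and the Higman embedding theorem}, Internat. J. Algebra Comput. 8 (1998), 235--294.

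\bibitem{CGM} A.~J.~Cain, R.~D.~Gray and A.~Malheiro, \textit{Finite Gr\"obner--Shirshov bases for plactic algebras and biautomatic structures for plactic monoids}, J. Algebra 423 (2015), 37--53.

\bibitem{CM} A.~J.~Cain and A.~Malheiro, \textit{Identities in plactic, hypoplactic, sylvester, Baxter, and related monoids}, Electron. J. Combin. 25 (2018), P3.30.

\bibitem{CO} F.~Ced\'o and J.~Okni\'nski, \textit{Plactic algebras}, J. Algebra 274 (2004), 97--117.

\bibitem{Davis} M.~Davis, \textit{A note on universal Turing machines}, in Automata Studies, Princeton University Press, 1956.

\bibitem{Grig84} R.~I.~Grigorchuk, \textit{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem{Grig88} R.~I.~Grigorchuk, \textit{Semigroups with cancellations of polynomial growth}, Mat. Zametki 43 (1988), 305--319.

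\bibitem{Gromov} M.~Gromov, \textit{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--73.

\bibitem{Gurevich} Yu.~Gurevich, \textit{The word problem for certain classes of semigroups}, Algebra i Logika 5 (1966), 25--35.

\bibitem{Higman} G.~Higman, \textit{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{IM} Z.~Izhakian and S.~W.~Margolis, \textit{Semigroup identities in the monoid of two-by-two tropical matrices}, Semigroup Forum 80 (2010), 191--218.

\bibitem{IMerlet} Z.~Izhakian and G.~Merlet, \textit{Semigroup identities of tropical matrices through matrix ranks}, arXiv preprint, 2018.

\bibitem{JK} M.~Johnson and M.~Kambites, \textit{Tropical representations and identities of plactic monoids}, Trans. Amer. Math. Soc. 374 (2021), 4423--4447; arXiv:1906.03991.

\bibitem{KS} O.~G.~Kharlampovich and M.~V.~Sapir, \textit{Algorithmic problems in varieties}, Internat. J. Algebra Comput. 5 (1995), 379--602.

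\bibitem{KO} \L.~Kubat and J.~Okni\'nski, \textit{Identities of the plactic monoid}, Semigroup Forum 90 (2015), 100--112.

\bibitem{Lam} T.~Y.~Lam, \textit{A First Course in Noncommutative Rings}, second edition, Springer, 2001.

\bibitem{Malcev} A.~I.~Mal'cev, \textit{Nilpotent semigroups}, Ivanov. Gos. Ped. Inst. Uchen. Zap. 4 (1953), 107--111.

\bibitem{Minsky} M.~L.~Minsky, \textit{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{Murskii} V.~L.~Murskii, \textit{Isomorphic embeddability of semigroups with countable sets of defining relations in finitely defined semigroups}, Mat. Zametki 1 (1967), 217--224.

\bibitem{Shneerson} L.~M.~Shneerson, \textit{Identities in finitely generated semigroups of polynomial growth}, J. Algebra 154 (1993), 67--85.

\bibitem{Smok} A.~Smoktunowicz, \textit{Some results in noncommutative ring theory}, in Proceedings of the International Congress of Mathematicians, Madrid 2006, Vol.~II, 259--269.

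\end{thebibliography}

\end{document}
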